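\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}
\def\CC{{\mathbf C}}
\def\RR{{\mathbf R}}
\def\ZZ{{\mathbf Z}}
\def\II{{\mathbf I}}
\def\KK{{\mathbf K}}
\def\one{{\mathbf 1}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cR{{\mathcal R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Mag}{Mag}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{A converse to Macdonald's conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Macdonald's product formulas characterize reflection groups.
The Gaussian moments of a product of real linear forms have a closed form if
and only if the forms define a Coxeter arrangement with invariant
multiplicities. The Dyson type constant terms attached to a set of pairwise
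non proportional lattice vectors have a closed form if and only if the
vectors, with their opposites, form a root system. We also give a
combinatorial lower bound for the maximum on the sphere of any product of
real linear forms, which is attained exactly in the Coxeter case.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}\label{gauss}
Let $\cA$ be a non empty finite set of linear hyperplanes in the Euclidean
space $\RR^n$. For each $H$ in $\cA$ choose an equation $\ell_H$ of norm $1$
and an integer $m_H\geq1$, the multiplicity of $H$. Set
$f:=\prod\ell_H^{m_H}$, $M:=\sum m_H$ and
$$
I(s):=(2\pi)^{-n/2}\int_{\RR^n}|f(x)|^se^{-|x|^2/2}dx .
$$
We say that $f$ is \emph{of Coxeter type} if $f^2$ is invariant under the
orthogonal reflection $r_H$ in every $H$ of $\cA$. This means that $\cA$ is
the set of mirrors of a finite Coxeter group and that the multiplicities are
invariant under that group. If moreover all $m_H$ equal $1$, and
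$d_1,\dots,d_n$ are the degrees of the group, then
\begin{equation}\label{mm}
I(2k)=2^{-Mk}\prod_i\frac{\Gamma(1+d_ik)}{\Gamma(1+k)} .
\end{equation}

\subsection{}\label{toric}
Let now $R$ be a non empty finite set of non zero, pairwise non proportional
vectors in $\ZZ^n$, and let $c_R(k)$ be the constant term of the Laurent
polynomial
$$
\prod_{\alpha\in R}(1-x^{\alpha})^k(1-x^{-\alpha})^k .
$$
If $R\cup-R$ is a root system, with degrees $d_i$, then
\begin{equation}\label{ct}
c_R(k)=\prod_i\binom{d_ik}{k}.
\end{equation}
Both (\ref{mm}) and (\ref{ct}) were conjectured by Macdonald \cite{Mac} and
proved by Opdam \cite{O1,O2}.

\subsection{}\label{closed}
Denef and Loeser \cite{DL}, building on \cite{And} and \cite{LS}, gave a
geometric reason for the shape of (\ref{mm}). The complement of the mirrors
in a complex quadric, divided by the group, has Euler characteristic $\pm1$.
So the integral satisfies a difference equation of order one, and its gamma
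factors can be read from monodromy. This explains why symmetry produces a
product formula. It does not tell whether symmetry is necessary, since a
single integral may satisfy a much smaller equation than the cohomology
suggests. We shall prove that it is necessary, even for a very generous
notion of formula.

We say that a sequence $u(k)$ \emph{has a closed form} if, for some integer
$L\geq1$, the sequence $u(Lk)$ is annihilated, for large $k$, by a product of
operators
$$
w(k)\longmapsto w(k+1)-r(k)w(k),\qquad r\in\CC(k).
$$
This includes finite sums of terms $c^k\prod_j\Gamma(a_jk+b_j)^{\pm1}$ with
positive rational $a_j$, and nested indefinite sums of such terms. It
includes all Liouvillian sequences in the sense of \cite{HS}, see
\cite{Reu,PZ}.

\begin{theorem}\label{main1}
The sequence $I(2k)$ has a closed form if and only if $f$ is of Coxeter type.
\end{theorem}

\begin{theorem}\label{main2}
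The sequence $c_R(k)$ has a closed form if and only if $R\cup-R$ is a root
system in the space it spans.
\end{theorem}

\subsection{}
No scalar product is given in Theorem \ref{main2}, so the reflections have to
be constructed. As an example, take for $R$ the vectors $e_i-e_j$ attached to
the edges of a simple graph. An irreducible root system of rank $r$ has at
least $r(r+1)/2$ positive roots. Hence the Dyson constant term of the graph
has a closed form exactly when all its blocks are complete graphs. For a
cycle of length $r$ the constant term is
$\sum_j(-1)^{rj}\binom{2k}{k+j}^r$. When $r\geq5$ is odd, this is one of the
sums for which de Bruijn \cite{dB} ruled out an analogue of Dixon's identity.

Unlike Theorem \ref{main1}, Theorem \ref{main2} concerns equal exponents
only. With unequal exponents there are product formulas that are not
invariant under the Weyl group, such as those of Dixon and Morris, and we do
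not classify them.

\subsection{}\label{mag}
From (\ref{mm}), Denef and Loeser deduced that the maximum of $f^2$ on the
unit sphere $S$ is
\begin{equation}\label{dlmax}
(4M)^{-M}\prod_id_i^{d_i},
\end{equation}
and they noted the lack of a direct proof. This value turns out to be the
equality case of an inequality valid for every $f$. For two chambers $C$ and
$D$ of $\cA$, let $d(C,D)$ be the sum of the multiplicities of the
hyperplanes separating them. Let $B(z):=(z^{d(C,D)})_{C,D}$ be Varchenko's
matrix \cite{Var}. The sum $\Mag(z)$ of the entries of $B(z)^{-1}$ is the
\emph{magnitude} \cite{Lei} of the space of chambers. It was studied by
Koizumi and Liu \cite{KL} when all $m_H$ equal $1$. They show that it then
depends only on the intersection lattice.

\begin{theorem}\label{main3}
For every $f$ as in \ref{gauss},
$$
\log\max_S|f|\ \geq\ -\int_0^\infty
\log\Bigl(\frac{1+e^{-Mt}}2\,\Mag(e^{-t})\Bigr)\frac{dt}{t^2},
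$$
with equality if and only if $f$ is of Coxeter type.
\end{theorem}

Besides (\ref{dlmax}), this contains the real polarization inequality
$\max_Sf^2\geq\prod(m_H/M)^{m_H}$, recently proved by Mart\'inez and
Ortega-Moreno \cite{MO} and, with weights, by Ouimet and Greaves \cite{OG}.
It is strictly stronger whenever the $\ell_H$ are linearly dependent, see
\ref{conclusion}.

\subsection{}
The paper is organized as follows. After the preliminaries of section
\ref{sec2}, we show in section \ref{sec3} that the coefficients of $B(z)$
act as monodromy operators: they preserve every difference equation
satisfied by a linear combination of integrals over chambers. A closed form
forces these operators to commute, and then all chambers have the same growth
series. In section \ref{sec4} we prove a reflection formula for the Gaussian
integrals of an arbitrary arrangement. Theorems \ref{main1}, \ref{main2} and
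\ref{main3} are proved in sections \ref{sec5}, \ref{sec6} and \ref{sec7}.

Several ingredients have antecedents. Gaussian integrals over shifted contours
are used in \cite{FHV}, Stokes matrices of arrangements are computed in
\cite{GS}, and a linear relation between chamber integrals governed by
Varchenko's matrix appears in \cite{Mat}. Arguments with entire functions are
central in Etingof's proof \cite{Et} of (\ref{mm}). Our reflection formula is
a twisted period relation, and a multiplicative relative of a theorem of
Pillai and Meng \cite{PM}. Coxeter arrangements are characterized by the
geometry of their chambers in \cite{EKR} and \cite{CW}, and we claim no
novelty for the multiplicity one case of Proposition \ref{cox}. In section
\ref{sec6} we use the point of view of Weyl groupoids \cite{Cu} and the
notion of formality of \cite{FR}. The earlier converse closest to ours that
we know of is that of Aoki and Kawanoue \cite{AK}, which concerns Weyl's
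denominator formula.

\section{Chambers and growth series}\label{sec2}

\subsection{The two settings}
We treat both problems together, with $V=\RR^n$. The letter $c$ denotes
positive constants.

In the \emph{Gaussian case} \ref{gauss}, $\cC$ is the set of chambers and
$I_C(s)$ is the part of $I(s)$ coming from $C$. In polar coordinates
$I_C=gJ_C$, where
$$
g(s)=2^{Ms/2}\,\frac{\Gamma((Ms+n)/2)}{\Gamma(n/2)},\qquad
J_C(s)=\int_{C\cap S}|f|^s ,
$$
and $S$ has total mass $1$. We set $\mu_C:=\max_{C\cap S}|f|$.

In the \emph{toric case} \ref{toric} we may assume that $R$ generates
$\ZZ^n$, and we view its elements as linear forms on $V$. The arrangement
$\cA$ consists of the hyperplanes $\alpha=j$, for $\alpha\in R$ and
$j\in\ZZ$, each with multiplicity $1$. Let $\cC$ be a set of representatives
of its chambers modulo $\ZZ^n$. We set
$$
f:=\prod_{\alpha\in R}2\sin\pi\alpha,\qquad
I_C(s)=J_C(s):=\int_C|f|^sdx,\qquad \|y\|:=\sum_{\alpha\in R}|\alpha(y)|,
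$$
and $g:=1$, $\mu_C:=\max_C|f|$, $I:=\sum_{C\in\cC}I_C$. Then $c_R(k)=I(2k)$.

In both cases $|J_C(s)|\leq\mu_C^{\re s}$ for $\re s\geq0$. The function $|f|$
has a single critical point on $C\cap S$, resp.\ on $C$, because
$\log|f|-M|x|^2/2$, resp.\ $\log|f|$, is strictly concave on $C$.

We put $N:=|\cC|$ and write $\langle\,,\rangle$ for the standard bilinear
form on $\CC^{\cC}$. We set $\II:=(I_C)_C$ and $I_v:=\langle v,\II\rangle$
for $v\in\CC^{\cC}$. The vector and the matrix with all entries $1$ are
denoted by $\one$ and $E$.

\subsection{Distance matrices}\label{dist}
Define $d(C,D)$ as in \ref{mag} and write $B(z)=\sum_{j\geq0}B_jz^j$. In the
toric case the $(C,D)$ entry of $B(z)$ is by definition
$\sum_{\lambda\in\ZZ^n}z^{d(C,D+\lambda)}$. The $B_j$ are real symmetric and
$B_0={\rm Id}$.

In the toric case $d(C,D)=\|x-y\|+O(1)$ for $x\in C$ and $y\in D$. So the
entries of $B_j$ are $O(j^n)$, and $r^{-n}\sum_{j\leq r}B_j$ tends to $cE$.
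In the Gaussian case $\sum B_j=E$, and $B(z)$ is positive definite for
$0<z<1$, being a principal submatrix of
\begin{equation}\label{tensor}
\bigotimes_{H\in\cA}\begin{pmatrix}1&z^{m_H}\\ z^{m_H}&1\end{pmatrix}.
\end{equation}

We say that $\cA$ has \emph{constant growth} if the series
$P(z):=\sum_Dz^{d(C,D)}$, taken over all chambers in $V$, does not depend on
$C$. Equivalently, $\one$ is an eigenvector of every $B_j$.

Let $X$ be a codimension two intersection of hyperplanes of $\cA$. Denote by
$\cA_X$ the set of hyperplanes containing $X$ and by $M_X$ the sum of their
multiplicities. The chambers of $\cA_X$ are called \emph{sectors}.

\begin{lem}\label{angle}
Assume $\cA$ has constant growth. If the walls of a sector $\Omega$ at $X$
have multiplicities $a$ and $b$, then for every chamber $C$
$$
\lim_{z\to1^-}\frac1{P(z)}\sum_{D\subset\Omega}z^{d(C,D)}=\frac{a+b}{4M_X}.
$$
\end{lem}

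\begin{proof}
Fix a general point of $X$. Let $C_\Omega$ be the chamber in $\Omega$
adjacent to it, and set $P_\Omega:=\sum_{D\subset\Omega}z^{d(C_\Omega,D)}$.
For $D\subset\Omega$ we have
$d(C_{\Omega'},D)=d_X(\Omega',\Omega)+d(C_\Omega,D)$, where $d_X$ is the
distance for $\cA_X$. Hence
$$
\sum_\Omega z^{d_X(\Omega',\Omega)}P_\Omega=P\quad\text{for all }\Omega'.
$$
By (\ref{tensor}) applied to $\cA_X$, this system has a unique solution. Put
$$
w_\Omega:=\frac1{1+z^a}-\frac{z^b}{1+z^b}
=\frac{1-z^{a+b}}{(1+z^a)(1+z^b)} .
$$
The sum $\sum_\Omega z^{d_X(\Omega',\Omega)}w_\Omega$ telescopes along the two
paths from $\Omega'$ to the opposite sector, and equals $1-z^{M_X}$. So
$P_\Omega/P=w_\Omega/(1-z^{M_X})$, which has the stated limit. Replacing
$C_\Omega$ by $C$ changes the distances by a bounded amount and does not
affect the limit.
\end{proof}

We shall also use two classical uniqueness statements.

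\begin{lem}\label{uniq}
\begin{enumerate}
\item[(1)] Let $F$ be holomorphic for $\re s\geq0$, with
$|F(s)|\leq c(1+|s|)^ce^{c\re s}$. If $h>0$ and $F(hk)=0$ for all large
integers $k$, then $F=0$.
\item[(2)] Let $F$ be holomorphic and $O(e^{c|s|})$ for large $|s|$ in the
closed right, or left, half-plane. Assume $F$ is polynomially bounded on the
imaginary axis and $F(i\tau)$ decays exponentially as $\tau\to+\infty$. Then
$F=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the bounded function $(1+s)^{-c}e^{-cs}F$ violates the Blaschke
condition. In (2), if $F\neq0$, Carleman's formula \cite[\S1.2]{Boas} shows
that $\int_{r_0}^r(\tau^{-2}-r^{-2})\log|F(i\tau)F(-i\tau)|\,d\tau$ is
bounded below as $r\to\infty$. By hypothesis it tends to $-\infty$.
\end{proof}

\section{Monodromy of difference equations}\label{sec3}

\subsection{Shifted contours}
The function $f$ does not vanish on the tube $C+iV$, so $|f|^s$ extends from
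$C$ to a holomorphic function $f_C^s$ on that tube. Choose $\xi\in C$. In the
Gaussian case we set, for $s\in\CC$,
$$
K_C(s):=(2\pi)^{-n/2}\int_Vf_C^s(\xi+iy)\,
e^{\frac12\sum_j(\xi_j+iy_j)^2}dy,
$$
which does not depend on $\xi$ by Cauchy's theorem. We also set
$\kappa(s):=e^{-i\pi Ms/2}$ and $g^*(s):=\Gamma(1-Ms/2)$. In the toric case
we set $\kappa:=i^n$, $g^*:=1$ and, for $\re s<0$,
$$
K_C(s):=\int_Vf_C^s(\xi+iy)\,dy .
$$
In both cases $K_C(\bar s)=\overline{K_C(s)}$. We define $\KK$ and $K_v$ in
the same way as $\II$ and $I_v$.

\begin{lem}\label{K}
The function $K_C$ is entire of order at most $1$ in the Gaussian case, and
extends holomorphically to $\CC\setminus[0,\infty)$ in the toric case. For
each $a\geq0$, the function $g^*(s)K_C(s+a)$ is $O(e^{c|s|})$ for
$\re s\leq0$ and $|s|$ large. Moreover
\begin{equation}\label{KBI}
\KK(s)=\kappa(s)\,B(e^{i\pi s})\,\II(s)
\end{equation}
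for $\re s\geq0$, with the restriction $\im s>0$ in the toric case.
\end{lem}

\begin{proof}
Consider the Gaussian case. We have $|f(\xi+iy)|\geq|f(\xi)|$, and the
argument of $f_C$ is at most $\pi M/2$ in absolute value. So $K_C$ is entire
of order at most $1$. Taking $\xi=(1+|s|)^{1/2}\xi_0$ with $\xi_0$ fixed, we
get
\begin{equation}\label{Kbound}
K_C(s+a)=O\bigl(e^{c|s|}(1+|s|)^{M\re s/2}\bigr)\qquad(\re s\leq0),
\end{equation}
and the bound on $g^*K_C$ follows from Stirling's formula. For $\re s\geq0$
let $\xi$ tend to $0$. If $-y$ lies in the chamber $D$, then $f_C^s(\xi+iy)$
tends to $|f(y)|^se^{i\pi s(d(C,D)-M/2)}$. This gives (\ref{KBI}).

In the toric case we rotate the contour. Let $j$ be an integer. The logarithm
of $|2\sin\pi u|$ on $(j,j+1)$ continues to the half-plane $\mp\im u>0$ as
$$
\pm i\pi(u-j-\tfrac12)+\log(1-e^{\mp2\pi iu}).
$$
Hence, for $0<\varphi\leq\pi/2$, continuation along rays from $\xi$ gives
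$$
\log f_C(\xi+e^{-i\varphi}y)=i\pi e^{-i\varphi}\|y\|+\rho_\varphi(y).
$$
Here $\rho_\varphi$ is bounded when $\varphi$ stays away from $0$, while
$\re\rho_\varphi$ and $|\im\rho_\varphi|$ are bounded above uniformly in
$\varphi$. Therefore the integral
$$
i^ne^{-in\varphi}\int_Vf_C^s(\xi+e^{-i\varphi}y)\,dy
$$
converges for $\varphi<\arg s<\varphi+\pi$, and is $O(|s|^{-n}e^{c|s|})$ in
closed subsectors. By Cauchy's theorem on each ray, these integrals agree on
their common domains, and for $\varphi=\pi/2$ we recover $K_C$. Together with
complex conjugation, this gives the continuation and the bound. Finally, for
$\re s\geq0$ and $\im s>0$, let $\varphi$ tend to $0$. The integrand tends to
$|f(\xi+y)|^se^{i\pi s\,d(C,D)}$ when $\xi+y\in D$, and dominated convergence
gives (\ref{KBI}).
\end{proof}

\subsection{}
Fix an even integer $h>0$ and set $\sigma F(s):=F(s+h)$. By a
\emph{difference operator} we mean a polynomial in $\sigma$ with coefficients
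in $\CC(s)$. We call a real symmetric matrix $A$ \emph{admissible} if
$TI_v=0$ implies $TI_{Av}=0$, for every difference operator $T$ and every
$v\in\CC^\cC$. Admissible matrices form a real vector space. For $\mu>0$, let
$Q_\mu$ be the projection onto the coordinates $C$ with $\mu_C=\mu$.

\begin{prop}\label{adm}
The matrices $B_j$, $E$ and $Q_\mu$ are admissible.
\end{prop}

\begin{proof}
Suppose $TI_v=0$. We may assume that $T$ has polynomial coefficients. Then so
does $g^{-1}Tg$, because $\sigma g/g$ is a polynomial. Set
$$
F_j:=g^{-1}\,TI_{B_jv},\qquad F:=g^*\kappa\,T(\kappa^{-1}K_v).
$$
Since $\sigma\kappa=\pm\kappa$, Lemma \ref{K} shows that $F$ is
$O(e^{c|s|})$ for large $|s|$ in the left half-plane. By Stirling's formula,
$|g^*\kappa g|(i\tau)$ is comparable to a power of $\tau$ as
$\tau\to+\infty$. By (\ref{KBI}) and complex conjugation, $F$ is thus
polynomially bounded at both ends of the imaginary axis. As $e^{i\pi s}$ is
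invariant under $\sigma$ and $F_0=0$, we have
$$
F(i\tau)=(g^*\kappa g)(i\tau)\sum_{j\geq1}e^{-\pi\tau j}F_j(i\tau),
$$
with $F_j(i\tau)=O(j^n\tau^c)$. So $F(i\tau)$ decays exponentially, and $F=0$
by Lemma \ref{uniq}\,(2). If $F_j$ is the first non zero term, the same
formula now shows that $F_j(i\tau)$ decays exponentially. This contradicts
Lemma \ref{uniq}\,(2) in the right half-plane. Hence every $B_j$ is
admissible, and so is $E$ by \ref{dist}.

Next write $J_C(s)=\int e^{sx}d\rho_C(x)$, where $\rho_C$ is the image measure
under $\log|f|$. It is supported in $(-\infty,\log\mu_C]$. It has a real
analytic density on the interior of this half-line, over which $\log|f|$ is a
proper analytic submersion. Under the Laplace transform, $\sigma$ and $s$
correspond to $e^{hx}$ and $-d/dx$. So $g^{-1}Tg$ corresponds to a
differential operator $\widetilde T$ with analytic coefficients, and the
distributions
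$$
u_\mu:=\widetilde T\sum_{\mu_C=\mu}v_C\rho_C
$$
add up to zero. Suppose $\mu$ is the largest value with $u_\mu\neq0$. Then
$u_\mu$ vanishes on some interval $(\log\mu-\varepsilon,\infty)$ and is
analytic on $(-\infty,\log\mu)$, which is absurd. So all $u_\mu$ vanish, that
is, $TI_{Q_\mu v}=0$.
\end{proof}

\begin{theorem}\label{growth}
In both settings, if $I(2k)$ has a closed form, then $\cA$ has constant growth
and all $\mu_C$ are equal.
\end{theorem}

\begin{proof}
Take $h=2L$, with $L$ as in \ref{closed}. By Lemma \ref{uniq}\,(1) there are
operators $T_j=\sigma-r_j(s)$ with $T_r\cdots T_1I=0$. Set
$$
V_j:=\{v\in\CC^\cC\mid T_j\cdots T_1I_v=0\},\qquad 0\leq j\leq r .
$$
For $v\in V_j$, the sequence $(T_{j-1}\cdots T_1I_v)(hk)$ solves a fixed
recurrence of order one. By Lemma \ref{uniq}\,(1) it vanishes for large $k$
only if $v\in V_{j-1}$. So $\dim V_j/V_{j-1}\leq1$.

Let $A$ be admissible. Both $A$ and $E$ preserve each $V_j$, so $[A,E]$ maps
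$V_j$ into $V_{j-1}$ for $j\geq1$. Being Hermitian, they also preserve the
Hermitian orthogonal $V'$ of $V_0$ in $V_r$. On $V'$ the commutator is
nilpotent and skew-Hermitian, hence zero.

For $v\in V_0$ we have $\langle v,\one\rangle I=I_{Ev}=0$. So $\one$ lies in
$V'$, and $NA\one=AE\one=EA\one$ is a multiple of $\one$. Apply this to
$A=B_j$ and to $A=Q_\mu$.
\end{proof}

\section{The reflection formula}\label{sec4}

In this section and the next one we are in the Gaussian case.

\begin{theorem}\label{refl}
Let $A$ be a real symmetric matrix commuting with all $B_j$ and all $Q_\mu$.
Then
$$
\langle A\II(s),\KK(-s)\rangle=\langle A\II(0),\one\rangle\qquad(\re s\geq0).
$$
In particular, for every $f$, every $\tau>0$ and $z=e^{-\pi\tau}$,
\begin{equation}\label{norm}
\bigl\langle\overline{\II(i\tau)},B(z)\II(i\tau)\bigr\rangle=z^{M/2}.
\end{equation}
\end{theorem}

\begin{proof}
Set $F(s):=\langle A\II(s),\KK(-s)\rangle$. By (\ref{Kbound}) it is
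$O(e^{c|s|})$ in the right half-plane. For real $\tau$, (\ref{KBI}) gives
\begin{equation}\label{herm}
F(-i\tau)=z^{-M/2}
\bigl\langle A\overline{\II(i\tau)},B(z)\II(i\tau)\bigr\rangle .
\end{equation}
This is polynomially bounded by Stirling's formula, and it is real because
$AB(z)$ is real symmetric. So $F$ extends by Schwarz reflection to an entire
function.

For $s>0$, the function $|f|^se^{-|x|^2/2}$ attains its maximum on $C$ at a
point $\xi$, with value $e_C=\mu_C^s(Ms/e)^{Ms/2}$. By concavity of $\log|f|$
it is at most $e_Ce^{-|x-\xi|^2/2}$ on $C$, so $I_C(s)\leq e_C$. Computing
$K_C$ with this $\xi$ gives $|K_C(-s)|\leq e_C^{-1}$. The entries of $A$
vanish unless the two chambers have the same $\mu$, so $F$ is bounded on the
positive axis.

By the Phragm\'en--Lindel\"of principle in each quadrant, $F$ is a
polynomial. Being bounded on a ray, it is constant. Since $\KK(0)=\one$, the
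first assertion follows. For (\ref{norm}), take $A={\rm Id}$.
\end{proof}

\begin{prop}\label{equal}
If $I(2k)$ has a closed form, then $I_C$ does not depend on $C$.
\end{prop}

\begin{proof}
By Theorem \ref{growth}, we may take in Theorem \ref{refl} the orthogonal
projection $A={\rm Id}-E/N$, for which the constant is $0$. As $B(z)$ is
positive definite and commutes with $A$, (\ref{herm}) gives $A\II(i\tau)=0$
for all $\tau>0$.
\end{proof}

\section{Recognizing Coxeter arrangements}\label{sec5}

\begin{prop}\label{cox}
If $\cA$ has constant growth and all chambers have the same Gaussian measure,
then $f$ is of Coxeter type.
\end{prop}

\begin{proof}
Number the hyperplanes $H_i$ of some $\cA_X$ in cyclic order, and let $m_i$ be
their multiplicities. The proportion of chambers in a sector equals its
measure. So, by Lemma \ref{angle}, the sectors between $H_i$ and $H_{i+1}$
have angle
\begin{equation}\label{theta}
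\theta_i=\frac\pi2\,\frac{m_i+m_{i+1}}{M_X}\leq\frac\pi2 .
\end{equation}
Call a triple $(H_{i-1},H_i,H_{i+1})$ \emph{asymmetric} if
$m_{i-1}\neq m_{i+1}$. If there is none at $X$, the $\theta_i$ are all equal,
and $r_{H_i}$ exchanges $H_{i+j}$ and $H_{i-j}$, which have the same
multiplicity. Any two hyperplanes belong to some $\cA_X$, so it suffices to
exclude asymmetric triples.

Suppose there are some. Let $p$ be the minimum of $\min(m_{i-1},m_{i+1})$ over
all of them, for all $X$. Call a hyperplane \emph{light} if its multiplicity
is less than $p$.

Two walls of a chamber bound a sector at their intersection. By
(\ref{theta}), the inward normals to the walls of a chamber have non positive
scalar products. They lie in an open half-space, so they are linearly
independent \cite[V, \S3.5]{Bbk}. Consequently, if $C$ and $C'$ share a facet
in $H$, their other walls correspond in pairs, one pair for each wall $X$ of
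that facet. Each pair has the form $H_{i\pm1}$, with $H=H_i$ in $\cA_X$. If
one member is light, then $m_{i-1}=m_{i+1}$ by the choice of $p$, and
$\theta_{i-1}=\theta_i$. So, if $\Lambda(C)$ is the set of inward unit normals
to the light walls of $C$, with their multiplicities,
\begin{equation}\label{light}
\Lambda(C')=r_H\Lambda(C).
\end{equation}

We claim that all chambers have the same number of walls of multiplicity $p$.
By (\ref{light}), $\Lambda(C)$ determines the sequences of hyperplanes crossed
by those galleries from $C$ that cross light hyperplanes only. The sets
underlying the sequences without repetition correspond bijectively to the
chambers separated from $C$ by light hyperplanes only. So the number of such
chambers at distance $p$ depends only on the isometry class of $\Lambda(C)$.
By (\ref{light}) again, it is independent of $C$. The other chambers at
distance $p$ are the neighbours of $C$ across walls of multiplicity $p$, so
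the claim follows from constant growth.

Choose an asymmetric triple realizing $p$, with middle hyperplane $H$, and
choose a positive side of $H$. Let $F\subset H$ be a facet of $\cA$, and let
$X\subset H$ be a codimension two intersection. Two sectors at $X$ are
adjacent to $F$, one on each side of $H$. Let $H^+$ and $H^-$ be their other
walls. Set
$$
\delta(F,X):=[m_{H^+}=p]-[m_{H^-}=p],
$$
where a bracket is $1$ if the equality holds and $0$ otherwise. This number
depends only on the side of $X$ in $H$ on which $F$ lies, and changes sign
with that side. By the claim, the sum of $\delta(F,X)$ over the walls $X$ of
$F$ is zero.

Now take $F$ maximizing the sum of $\delta(F,X)$ over all $X\subset H$.
Crossing a wall $X$ of $F$ changes this sum by $-2\delta(F,X)$. So
$\delta(F,X)\geq0$ on all walls of $F$, hence $\delta(F,X)=0$ on all of them,
and the neighbours of $F$ are also maximizers. By connectedness $\delta$
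vanishes identically, which contradicts the choice of $H$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{pf1}
If $I(2k)$ has a closed form, then $f$ is of Coxeter type by Theorem
\ref{growth}, Proposition \ref{equal} at $s=0$, and Proposition \ref{cox}.

The other implication is known \cite{O1,O2}, and it also follows quickly from
the above. If $f$ is of Coxeter type, the $r_H$ generate a group that is
transitive on chambers. So $I_C=I/N$, and $K_C=K$ does not depend on $C$.
Theorem \ref{refl} and (\ref{KBI}) become
\begin{equation}\label{coxrefl}
I(s)K(-s)=1,\qquad NK(s)=\kappa(s)P(e^{i\pi s})I(s)\qquad(\re s\geq0).
\end{equation}
Thus the zeros of $K$ are those of $P(e^{i\pi s})$ with $\re s>0$, with the
same multiplicities. So $I(s+2)/I(s)=K(-s)/K(-s-2)$ has finitely many zeros
and poles. By Hadamard's theorem it is a rational function times $e^{as}$. It
is positive for $s>0$, and $\log I(s)=O(s\log s)$, so $a=0$. \qed

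\section{Recognizing root systems}\label{sec6}

\subsection{}\label{nu}
In this section we are in the toric case and assume that $\cA$ has constant
growth. Set $\Phi:=R\cup-R$, and let $\nu$ be the probability measure on $V$
proportional to $e^{-\|y\|}dy$. We define the \emph{angle} of a sector as
$2\pi$ times the $\nu$-measure of its translate to the origin.

The chambers form finitely many orbits under $\ZZ^n$, and
$d(C,D)=\|y\|+O(1)$ for fixed $C$ and $y\in D$. By Riemann sums, the limit in
Lemma \ref{angle} is therefore the $\nu$-measure of the translated sector.
Hence \emph{if $X$ lies on exactly $m$ hyperplanes, all sectors at $X$ have
angle $\pi/m$.} By a \emph{plane} we shall mean a two dimensional subspace of
$V^*$ spanned by elements of $\Phi$.

\begin{lem}\label{rk2}
For every plane $\Pi$, the set $\Phi\cap\Pi$ is a root system.
\end{lem}

\begin{proof}
Number its elements $\alpha_j$, $j\in\ZZ/2m$, in cyclic order, so that
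$\alpha_{j+m}=-\alpha_j$. Consecutive hyperplanes $\ker\alpha_j$ make the
angle $\pi/m$. Let $i\not\equiv j$ modulo $m$, and let $x$ be a point where
$\alpha_i$ and $\alpha_j$ are integers. The hyperplanes of $\cA$ containing
$x+\Pi^\perp$ are also equally spaced. So the indices $l$ with
$\alpha_l(x)\in\ZZ$ form a coset of a subgroup of $\ZZ/m$, and in particular
$\alpha_{2j-i}(x)\in\ZZ$. This holds for all such $x$, so
$\alpha_{2j-i}\in\ZZ\alpha_i+\ZZ\alpha_j$. Symmetrically,
$\alpha_i\in\ZZ\alpha_{2j-i}+\ZZ\alpha_j$. Since $\alpha_i$ and
$\alpha_{2j-i}$ lie on opposite sides of $\RR\alpha_j$, we get
\begin{equation}\label{sym}
\alpha_i+\alpha_{2j-i}\in\ZZ\alpha_j,\qquad
\det(\alpha_i,\alpha_j)=\det(\alpha_j,\alpha_{2j-i}).
\end{equation}
Thus $\det(\alpha_j,\alpha_{j+1})$ is constant, say $1$, and
$\alpha_{j-1}+\alpha_{j+1}=c_j\alpha_j$ with
$c_j=\det(\alpha_{j-1},\alpha_{j+1})$. We have $c_{j+2}=c_j$, by (\ref{sym})
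if $m>2$ and trivially if $m=2$. So the linear map fixing $\alpha_j$ and
exchanging $\alpha_{j\pm1}$ sends every $\alpha_i$ to $\alpha_{2j-i}$. Its
opposite is a reflection with vector $\alpha_j$ that preserves $\Phi\cap\Pi$.
The integrality axiom is (\ref{sym}).
\end{proof}

For $\alpha,\beta\in\Phi$ we may now define the Cartan integer
$n(\beta,\alpha)$, by computing it in the plane they span, with
$n(\pm\alpha,\alpha)=\pm2$. We have to show that it is linear in $\beta$.

\begin{lem}\label{rk3}
If $U\subset V^*$ has dimension $3$ and is spanned by elements of $\Phi$, then
$\Phi\cap U$ is a root system.
\end{lem}

\begin{proof}
Consider the central arrangement defined by $\Phi\cap U$ in $V/U^\perp$, and a
chamber $C$ of it with dihedral angles $\pi/m_1,\dots,\pi/m_k$. Girard's
formula
$$
4\pi\,\nu(C)=\sum_i\pi/m_i-(k-2)\pi
$$
holds for the image of $\nu$. For $k=3$ it follows from inclusion and
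exclusion and from central symmetry, and in general by triangulation. Since
$\nu(C)>0$, we get $k=3$ and $\sum1/m_i>1$. In particular every chamber has a
right angle.

Identify each wall of a chamber with the element of $\Phi$ that defines it and
is positive on the chamber. Let $\alpha_1,\alpha_2,\alpha_3$ be the walls of
$C$, with angles $\pi/m_{jk}$, and set $n_{jk}:=n(\alpha_j,\alpha_k)$. Any two
of them form a basis of the root system of their plane. So the neighbour $C'$
of $C$ across $\alpha_1$ has walls $\alpha'_j=\alpha_j-n_{j1}\alpha_1$. We
claim that $n'_{jk}=n_{jk}$.

For pairs containing the index $1$, this holds in the corresponding plane.
Consider the pair $\{2,3\}$. If $n_{21}=n_{31}=0$, the two walls do not
change. If both are non zero, $m_{23}=m'_{23}=2$. So assume $n_{31}=0$ and
$m_{12}\geq3$. Four chambers surround the edge $\alpha_1=\alpha_3=0$ of $C$.
Computing along both paths the remaining wall of the one opposite to $C$, and
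comparing the coefficients of $\alpha_3$, we find $n'_{23}=n_{23}$. It remains
to see that $n'_{32}=n_{32}$, and we may assume $m_{23},m'_{23}\geq3$. If
$m_{12}\geq4$, then $m_{23}=m'_{23}=3$ and we are done.

If $m_{12}=3$, six chambers $C_0=C$, $C_1=C'$, \dots, $C_5$ surround the edge
$\alpha_1=\alpha_2=0$. The walls $\beta_0,\dots,\beta_5$ through which one
leaves them are
$$
\alpha_1,\quad\alpha_1+\alpha_2,\quad\alpha_2,\quad
-\alpha_1,\quad-\alpha_1-\alpha_2,\quad-\alpha_2 .
$$
The walls $\gamma_t$ opposite to that edge satisfy
$\gamma_{t+1}=\gamma_t+c_t\beta_t$, so $\sum c_t\beta_t=0$. Here $c_0=0$,
while $c_1=-n'_{32}$ and $c_5=-n_{32}$ are not zero. Each $C_t$ has a right
angle, so $c_{t-1}c_t=0$, whence $c_2=c_4=0$. The coefficient of $\alpha_2$
now gives $c_1=c_5$, and the claim is proved.

Let $W\subset{\rm GL}(U)$ be generated by the reflections
$t_j:\alpha_k\mapsto\alpha_k-n_{kj}\alpha_j$. By the claim and induction on the
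length of $w\in W$, the $w\alpha_k$ are the walls of a chamber with Cartan
integers $n_{jk}$, whose neighbour across $w\alpha_j$ has walls
$wt_j\alpha_k$. All chambers arise in this way, so $\Phi\cap U$ is the set of
all $w\alpha_j$. It is stable under the reflections $wt_jw^{-1}$, and it
satisfies the integrality axiom because $W$ preserves $\sum\ZZ\alpha_k$.
\end{proof}

Conditions in low rank cannot suffice, as a generic set of vectors shows. The
missing global information comes from the measure $\nu$.

\begin{prop}\label{formal}
Let $a:\Phi\to\RR$ be an odd function that is linear on $\Phi\cap\Pi$ for
every plane $\Pi$. Then $a$ is the restriction of a linear form on $V^*$.
\end{prop}

\begin{proof}
Set $\omega(\alpha,\beta):=\int\sgn\alpha\,\sgn\beta\,d\nu$. In the notation
of the proof of Lemma \ref{rk2}, we have
$\omega(\alpha_i,\alpha_j)=1-2|i-j|/m$ for $|i-j|\leq m$. So
$\omega(\alpha,\cdot)$ changes sign under the reflection of $\Pi$ with vector
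$\alpha$. Hence $\sum_{\beta\in\Phi\cap\Pi}\omega(\alpha,\beta)\beta$ is a
multiple of $\alpha$. This relation takes place in $\Pi$, so $a$ respects it.
Summing over the planes containing $\alpha\in R$, we find a real number
$b_\alpha$ with
\begin{equation}\label{sumrule}
\sum_{\beta\in R\setminus\{\alpha\}}\omega(\alpha,\beta)\,\beta
=b_\alpha\alpha,\qquad
\sum_{\beta\in R\setminus\{\alpha\}}\omega(\alpha,\beta)\,a(\beta)
=b_\alpha a(\alpha).
\end{equation}

Let $\cR\subset\RR^R$ be the space of relations $\sum\eta_\alpha\alpha=0$. We
may assume $\cR\neq0$. For $u\in\RR^R$, Fourier inversion gives
$$
Z(u):=\int_V\exp\Bigl(-\sum_{\alpha\in R}|\alpha(y)+u_\alpha|\Bigr)dy
=c\int_{\cR}\frac{e^{i\langle u,\eta\rangle}\,d\eta}
{\prod_\alpha(1+\eta_\alpha^2)} .
$$
For each $\alpha$, the $\eta_\beta$ with $\beta\neq\alpha$ include a system of
coordinates on $\cR$. So the last integrand remains integrable after
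multiplication by $\eta_\alpha^2$, and $Z$ is of class $C^2$.

Let $\Theta$ be the Hessian of $Z/Z(0)$ at $0$. The first expression shows
that $\Theta_{\alpha\beta}=\omega(\alpha,\beta)$ for $\alpha\neq\beta$. It
also shows that $Z$ is invariant under translation by the vectors
$(\alpha(y))_\alpha$, so these lie in the kernel of $\Theta$. By the first
relation in (\ref{sumrule}), $\Theta_{\alpha\alpha}=-b_\alpha$. By the second
one, $\Theta a=0$. The other expression for $Z$ now gives
$$
\int_{\cR}\frac{\langle a,\eta\rangle^2\,d\eta}
{\prod_\alpha(1+\eta_\alpha^2)}=0 .
$$
So $a$ is orthogonal to every relation, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
If $\Phi$ is a root system, (\ref{ct}) is a closed form. Conversely, if
$c_R(k)$ has a closed form, then $\cA$ has constant growth by Theorem
\ref{growth}. Fix $\alpha\in\Phi$. A plane spans with $\alpha$ a space of
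dimension at most $3$. So, by Lemmas \ref{rk2} and \ref{rk3}, the function
$n(\cdot,\alpha)$ is linear on each plane. By Proposition \ref{formal} it
extends to a linear form $\alpha^\vee$. This form is integral on $\Phi$, takes
the value $2$ at $\alpha$, and the reflection
$\beta\mapsto\beta-\alpha^\vee(\beta)\alpha$ preserves $\Phi$ by Lemma
\ref{rk2}. These are the axioms of a root system \cite[VI, \S1.1]{Bbk}. \qed

\section{The maximum on the sphere}\label{sec7}

We return to the Gaussian case. Set $\mu:=\max_S|f|$ and
$$
b(z):=\frac{1+z^M}2\Mag(z),\qquad
\Psi(s):=\frac{\sqrt\pi\,I(s)}{2^{Ms/2}\,\Gamma((Ms+1)/2)} .
$$
Thus $\Psi$ is the quotient of $I$ by the same integral for $x_1^M$.

\begin{prop}\label{cs}
We have $|\Psi(i\tau)|^2\leq b(e^{-\pi\tau})$ for $\tau>0$. Equality holds for
all $\tau>0$ if and only if $f$ is of Coxeter type.
\end{prop}

\begin{proof}
Let $z=e^{-\pi\tau}$. For $x\in\CC^\cC$, the Cauchy--Schwarz inequality gives
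\begin{equation}\label{var}
|\langle\one,x\rangle|^2\leq\Mag(z)\,\langle\bar x,B(z)x\rangle,
\end{equation}
with equality exactly when $x$ is proportional to $B(z)^{-1}\one$. Taking
$x=\II(i\tau)$ and using (\ref{norm}), we get
$|I(i\tau)|^2\leq z^{M/2}\Mag(z)$. Since
$|\Gamma(\frac12+iy)|^2=\pi/\cosh\pi y$, this is the stated inequality. In the
Coxeter case both $\II$ and $B(z)^{-1}\one$ are multiples of $\one$, so
equality holds.

Conversely, assume equality for all $\tau>0$. As $B(z)^{-1}\one=\one+O(z)$,
the differences $(J_C-J_D)(i\tau)$ decay exponentially. They vanish by Lemma
\ref{uniq}\,(2), so all $I_C$ are equal. The vector $\II(i\tau)$ is not zero
by (\ref{norm}), so $B(z)^{-1}\one$ is a multiple of $\one$. Thus $\cA$ has
constant growth, and Proposition \ref{cox} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
The function $\Psi$ is holomorphic near the closed right half-plane, where
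$\Psi(s)\mu^{-s}$ is polynomially bounded. Moreover $x^{-1}\log\Psi(x)$ tends
to $\log\mu$ as $x\to+\infty$. Nevanlinna's representation
\cite[\S6.5]{Boas} therefore reads, for $x>0$,
$$
\log\Psi(x)=x\log\mu+\sum_w\log\Bigl|\frac{x-w}{x+\bar w}\Bigr|
+\frac x\pi\int_0^\infty\frac{\log|\Psi(i\tau)|^2}{x^2+\tau^2}\,d\tau .
$$
Here $w$ runs over the zeros of $\Psi$ with $\re w>0$, so the sum is at most
$0$.

Each $\ell_H$ has the same Gaussian law as $x_1$. Hence $\Psi(0)=1$ and
$\Psi'(0)=0$, and $\log\Psi(s)=O(s^2)$ near $0$. Dividing by $x$ and letting
$x$ tend to $0$, we obtain
$$
\log\mu\ \geq\ -\frac1\pi\int_0^\infty\log|\Psi(i\tau)|^2\,
\frac{d\tau}{\tau^2}\ \geq\ -\int_0^\infty\log b(e^{-t})\,\frac{dt}{t^2}.
$$
By Proposition \ref{cs}, the second inequality holds, and is an equality
exactly when $f$ is of Coxeter type. In that case $\Psi$ has no zeros by
(\ref{coxrefl}), so the first one is an equality too. \qed

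\subsection{Conclusion}\label{conclusion}
It remains to derive the two consequences announced after Theorem
\ref{main3}. Let $\phi(t)$ be either $\log\cosh(t/2)$ or
$\log(2t^{-1}\sinh(t/2))$. If $a_j>0$ and $\sum e_ja_j=0$, Frullani's formula
applied to $\phi(t)/t$ gives
\begin{equation}\label{frul}
\int_0^\infty\sum_je_j\,\phi(a_jt)\,\frac{dt}{t^2}
=\frac12\sum_je_ja_j\log a_j .
\end{equation}

Since $\Mag(z)$ is the best constant in (\ref{var}), it is at most the best
constant for the full matrix (\ref{tensor}), namely $\prod2/(1+z^{m_H})$. So
$$
b(e^{-t})\leq\frac{\cosh(Mt/2)}{\prod_H\cosh(m_Ht/2)} .
$$
With Proposition \ref{cs}, this shows that the integral in Theorem
\ref{main3} converges. With (\ref{frul}), it gives
$\mu^2\geq\prod(m_H/M)^{m_H}$. If the $\ell_H$ are linearly dependent, then
$\Mag(0)=N<2^{|\cA|}$, so the bound of Theorem \ref{main3} is strictly
better.

Finally, let $f$ be of Coxeter type with all $m_H$ equal to $1$. Then
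$\Mag=N/P$, where $P(z)=\prod(1-z^{d_i})/(1-z)$ by \cite{Sol}. Hence
$$
b(e^{-t})=\frac{\sinh Mt}{2\sinh(Mt/2)}
\prod_i\frac{d_i\sinh(t/2)}{\sinh(d_it/2)},
$$
and (\ref{frul}) gives $\mu^2=(4M)^{-M}\prod d_i^{d_i}$. This is
(\ref{dlmax}), obtained without appeal to Macdonald's formula.

\begin{thebibliography}{99}

\bibitem{And} G. Anderson, \emph{Local factorization of determinants of
twisted DR cohomology groups}, Compositio Math. \textbf{83} (1992).

\bibitem{AK} H. Aoki, H. Kawanoue, \emph{A characterization of root systems
from the viewpoint of denominator formulae}, arXiv:2503.03605.

\bibitem{Boas} R. P. Boas, \emph{Entire functions}, Academic Press, 1954.

\bibitem{Bbk} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV,
V, VI, Hermann, 1968.

\bibitem{dB} N. G. de Bruijn, \emph{Asymptotic methods in analysis},
North-Holland, 1958.

\bibitem{CW} H. Chen, E. Wang, \emph{Characterizations of Coxeter
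arrangements}, arXiv:2612.44099.

\bibitem{Cu} M. Cuntz, \emph{Crystallographic arrangements: Weyl groupoids
and simplicial arrangements}, Bull. London Math. Soc. \textbf{43} (2011).

\bibitem{DL} J. Denef, F. Loeser, \emph{Macdonald integrals and monodromy},
arXiv:math/0103094.

\bibitem{EKR} R. Ehrenborg, C. Klivans, N. Reading, \emph{Coxeter
arrangements in three dimensions}, Beitr. Algebra Geom. \textbf{57} (2016).

\bibitem{Et} P. Etingof, \emph{A uniform proof of the Macdonald--Mehta--Opdam
identity for finite Coxeter groups}, arXiv:0903.5084.

\bibitem{FR} M. Falk, R. Randell, \emph{On the homotopy theory of
arrangements}, Adv. Stud. Pure Math. \textbf{8} (1987).

\bibitem{FHV} M. Feigin, M. Halln\"as, A. Veselov, \emph{Baker--Akhiezer
functions and generalised Macdonald--Mehta integrals}, arXiv:1210.5270.

\bibitem{GS} A. Glutsyuk, C. Sabot, \emph{Stokes matrices of hypergeometric
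integrals}, arXiv:0712.1707.

\bibitem{HS} P. Hendriks, M. Singer, \emph{Solving difference equations in
finite terms}, J. Symbolic Comput. \textbf{27} (1999).

\bibitem{KL} J. Koizumi, Y. Liu, \emph{Magnitude homology of real hyperplane
arrangements}, arXiv:2604.03718.

\bibitem{Lei} T. Leinster, \emph{The magnitude of metric spaces}, Doc. Math.
\textbf{18} (2013).

\bibitem{LS} F. Loeser, C. Sabbah, \emph{\'Equations aux diff\'erences finies
et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math.
Helv. \textbf{66} (1991).

\bibitem{Mac} I. G. Macdonald, \emph{Some conjectures for root systems}, SIAM
J. Math. Anal. \textbf{13} (1982).

\bibitem{MO} \'A. D. Mart\'inez, O. Ortega-Moreno, \emph{Polarization
problems and Coxeter systems}, arXiv:2605.28744.

\bibitem{Mat} J. Matuzas, \emph{The second pole of Witten zeta functions and
exact evaluations in types $F_4$ and $D_5$}, arXiv:2608.16363.

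\bibitem{O1} E. Opdam, \emph{Some applications of hypergeometric shift
operators}, Invent. Math. \textbf{98} (1989).

\bibitem{O2} E. Opdam, \emph{Dunkl operators, Bessel functions and the
discriminant of a finite Coxeter group}, Compositio Math. \textbf{85} (1993).

\bibitem{OG} F. Ouimet, D. Greaves, \emph{A proof of the strong Gaussian
product inequality conjecture}, arXiv:2609.20234.

\bibitem{PZ} M. Petkov\v sek, H. Zakraj\v sek, \emph{Solving linear
recurrence equations with polynomial coefficients}, IMFM preprint 1185,
Ljubljana, 2013.

\bibitem{PM} N. Pillai, X.-L. Meng, \emph{An unexpected encounter with Cauchy
and L\'evy}, Ann. Statist. \textbf{44} (2016).

\bibitem{Reu} C. Reutenauer, \emph{On a matrix representation for
polynomially recursive sequences}, Electron. J. Combin. \textbf{19} (2012).

\bibitem{Sol} L. Solomon, \emph{The orders of the finite Chevalley groups},
J. Algebra \textbf{3} (1966).

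\bibitem{Var} A. Varchenko, \emph{Bilinear form of real configuration of
hyperplanes}, Adv. Math. \textbf{97} (1993).

\end{thebibliography}

\end{document}
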